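# Local universality for the singular values of long products of random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P=X_M\cdots X_1$ be a product of independent real or complex rectangular matrices whose dimensions are comparable to $N$ and whose entries are i.i.d. and subgaussian. For $(\log N)^C\le M\le N^D$, with $D$ arbitrary, we prove that the local singular value statistics of $P$, at the soft edge and in the bulk, agree with those of a Gaussian product after an explicit translation by the fourth cumulant. Only two moments are matched. In particular, the transition from Tracy–Widom to Gaussian fluctuations at $M\asymp N$ is universal. For entries with a bounded density we also determine the individual Lyapunov exponents to an accuracy much finer than their spacing.

## 1. Introduction

### Previous results

Lenczewski and Sałapata [16] identified the limiting singular value moments of a product of rectangular Gaussian matrices as multivariate Fuss–Narayana polynomials. This describes the spectrum globally, for a fixed number of factors. The behaviour of individual singular values when both $M$ and $N$ grow appears in Deift's list of open problems [4]. The best previous results are the following.

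* **Complex Gaussian factors.** Liu, Wang and Zhang [18] obtained the sine and Airy kernels for fixed $M$. Akemann, Burda and Kieburg [3] and Liu, Wang and Wang [17] found a phase transition. There are GUE statistics for $M\ll N$, new critical processes for $M\asymp N$, and an equally spaced "picket fence" with Gaussian fluctuations for $M\gg N$. Gu [7] treats rectangular factors.
* **Unitarily invariant factors.** Ahn [1] proved universality at the edge for $M\asymp N$.
* **General i.i.d. entries.** The global law of long products is universal, by Isopi and Newman [12] and Hanin and Jiang [9]. Hanin and Nica [10] found the law of $|Pv|$ for a fixed vector $v$.
* **Related models of fixed degree.** Local universality is known for the complex eigenvalues of products under four-moment matching [14], and in the bulk for noncomposite polynomials of Wigner matrices [8].

Universality of the local singular value statistics for i.i.d. entries was conjectured in [3] and in [1, §1.4], and is listed as open in [9]. Ahn and Van Peski [2] conjectured the picket fence for the Lyapunov exponents. We prove these conjectures for subgaussian i.i.d. entries, away from the hard edge.

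### Results

Let $\mathbb F=\mathbb R$ ($\beta=1$) or $\mathbb F=\mathbb C$ ($\beta=2$). Fix $K\ge 2$ and $\delta\in(0,1)$. Let $X_1,\dots,X_M$ be independent, with $X_m$ of size $N_m\times N_{m-1}$ and $N\le N_m\le KN$. The entries of $X_m$ are independent copies of an $\mathbb F$-valued variable $x=x^{(m)}$ such that
$$\mathbb Ex=0,\qquad \mathbb E|x|^2=1,\qquad \mathbb Ee^{|x|^2/K}\le2,\qquad \mathbb Ex^2=0\ \text{ if }\mathbb F=\mathbb C .$$
Let $\kappa_m=\mathbb E|x^{(m)}|^4-1-2/\beta$ be the fourth cumulant. Let $P^{\rm G}$ be the product of standard Gaussian matrices over $\mathbb F$ of the same sizes.

Write $s_1(Y)\ge s_2(Y)\ge\cdots$ for the singular values of $Y$, and put $\xi_j(Y)=\log s_j(Y)^2$. Define
$$\mu_k=\sum_{m=1}^M\log(N_m-k),\qquad \sigma_k=k\sum_{m=1}^M\frac{\kappa_m}{N_mN_{m-1}} .$$
The rough location of $\xi_k(P)$ is $\mu_k$ (Lemma 3), so the mean spacing has order $M/N$. Up to $O(\log N)$, $\mu_k$ is the value of $\log|1/x|$ at $g=-k$ in the Fuss–Narayana equation $g=x\prod_{m=0}^M(g+N_m)$ of [16].

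For a smooth function of several real variables, set
$$[F]=\max_{1\le r\le6}\ \sup_y\sum_{j_1,\dots,j_r}|\partial_{j_1}\cdots\partial_{j_r}F(y)| .$$

**Theorem A.** *Fix $D,q\ge1$. There is $C=C(K,\delta,D,q)$ such that the following holds for $N\ge C$ and $(\log N)^C\le M\le N^D$. Let $1\le k\le(1-\delta)N$, $0<h\le N^D$, and*
$$I=\{j\ge1:\ |j-k|\le(\log N)^q(1+N/M)\}.$$
*For every $F:\mathbb R^I\to[-1,1]$ with $[F]\le1$,*
$$\left|\mathbb EF\Big(\Big(\frac{\xi_j(P)+\sigma_k}h\Big)_{j\in I}\Big)-\mathbb EF\Big(\Big(\frac{\xi_j(P^{\rm G})}h\Big)_{j\in I}\Big)\right|\le(\log N)^C\,\frac{M}{Nh}\Big(\frac1{\sqrt M}+\frac1{\sqrt N}\Big).$$

We set $F=0$ if an argument is $-\infty$. The theorem compares individual singular values below the scale of their spacing, with no averaging over energy or index. For square factors with a common cumulant $\kappa$, the translation at $k=uN$ equals $\kappa u(1-u)$ mean spacings, at every depth.

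**Corollary B.** *Let $N\to\infty$ with $(\log N)^C\le M\le N^D$, where $C$ is large enough.*

*(a) Suppose $k\le(1-\delta)N$, $|E-\mu_k|\le(\log N)^q(1+M/N)$ and $h\asymp M/N$. If the point process $\{(\xi_j(P^{\rm G})-E)/h\}_j$ converges in law, then $\{(\xi_j(P)+\sigma_k-E)/h\}_j$ has the same limit.*

*(b) For square complex factors, $\xi_1=\xi_1(P)$ behaves as follows.*

* *If $M/N\to0$, then*
$$2^{1/3}\Big(\frac N{M+1}\Big)^{2/3}\Big(\xi_1-\log\frac{N^M(M+1)^{M+1}}{M^M}\Big)$$
*converges to the GUE Tracy–Widom law.*
* *If $M/N\to\gamma\in(0,\infty)$, then $\mathbb P\big(\xi_1-(M+1)(\log N-\frac1{2N})\le y\big)$ converges to the critical distribution function $F_{\rm crit}(y;\gamma)$ of [17].*
* *If $M/N\to\infty$ and $M\le N^{2-c}$ for some $c>0$, then $\sqrt{N/M}\,\big(\xi_1-(M+1)\psi(N)\big)$ converges to a standard normal variable. Here $\psi$ is the digamma function.*

For square complex factors, part (a) transfers the sine process of [17, Theorem 1.3] and the critical edge and bulk processes of [17, Theorem 1.2 and §3.2] to general entries.

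**Theorem C.** *Suppose the factors are $N\times N$, and all entries have the same law, with fourth cumulant $\kappa$ and a density on $\mathbb F$ bounded by $K$. Let $\Lambda_k=\lim_{M\to\infty}M^{-1}\log s_k(P)$ be the Lyapunov exponents. Uniformly in $k\le(1-\delta)N$,*
$$2\Lambda_k=\log\frac2\beta+\psi\Big(\frac{\beta(N-k+1)}2\Big)-\frac{\kappa k}{N^2}+O\Big(\frac{(\log N)^C}{N^{3/2}}\Big).$$
*In particular, $2(N-k)(\Lambda_k-\Lambda_{k+1})\to1$.*

We do not treat depths below $(\log N)^C$ or indices above $(1-\delta)N$. For real entries, Theorem A reduces the local statistics to the real Gaussian case, whose limit processes we do not identify.

### Method

In a long product, only about $1+N/M$ singular values have any given order of magnitude. This gives a small parameter $\varepsilon\approx M^{-1/2}+N^{-1/2}$, which is absent for a single matrix.

We replace the factors by Gaussian ones, one row at a time. Gaussian factors can be moved to the other end of the product, as in [11], so the factor being replaced is always the outermost one. The effect of a row is expanded in $\varepsilon$. The first-order term is matched by adjusting the variance of the Gaussian row, which produces $\sigma_k$. The remainder is small enough to sum over all rows of all factors.

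The replacement scheme descends from Tao and Vu [21]. Other borrowed ideas are credited where they are used.

## 2. Preliminaries

Constants $c,C$ depend only on the fixed parameters, and $N$ is large. We use the following terms.

* A quantity is *negligible* if it is $O(N^{-p})$ for every $p$.
* An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.
* $Y\prec y$, or $Y=O_\prec(y)$, means that $|Y|\le(\log N)^Cy$ w.o.p.
* $Y$ is *tame* if $\|Y\|_{L^p}\le C_pN^C$ for every $p$.

All bounds are uniform in the indices, so polynomially many of them hold simultaneously. For tame variables and $y\ge N^{-C}$, the bound $Y\prec y$ passes to moments and to conditional expectations. By truncation and Azuma's inequality, a sum of $r\le N^C$ tame martingale differences that are $\prec y$ is $\prec y\sqrt r$. We also use the standard subgaussian bounds for operator norms, linear forms and quadratic forms (Hanson–Wright).

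A *layer* is a random matrix with both dimensions between $N-O(1)$ and $KN$ and with independent centred entries. The entries have bounded subgaussian norms and variances $1+O(1/N)$, and satisfy $\mathbb Ex^2=0$ in the complex case. Put
$$b=\lfloor(1-\delta/4)N\rfloor,\qquad \mathbf 1=(1,\dots,1)^T.$$

**Lemma 1.** *Let $X$ be a layer and $\mathcal V$ a deterministic subspace of dimension at most $b$. W.o.p. $\|X\|\le C\sqrt N$, and $|Xw|\ge c\sqrt N|w|$ for all $w\in\mathcal V$.*

*Proof.* The norm bound is standard. For the lower bound we follow Rudelson and Vershynin [20]. Let $X$ have $n$ rows. Call a unit vector *compressible* if it is within $\rho$ of a vector with at most $\rho N$ nonzero coordinates.

The compressible vectors have a $C\rho$-net of size $\exp(C\rho\log(1/\rho)N)$. For a fixed unit vector, Bernstein's inequality gives $\mathbb P(|Xw|\le\sqrt n/2)\le2e^{-cn}$. A union bound handles all compressible vectors if $\rho$ is a small constant.

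Let $w$ be incompressible. Deleting its $\lfloor\rho N\rfloor$ largest coordinates leaves a vector of length at least $\rho$ whose coordinates are at most $(\rho N)^{-1/2}$. For a row $x^*$ of $X$, the Berry–Esseen theorem in $\mathbb R^\beta$ gives
$$\mathbb P(|x^*w|\le r)\le C_\rho(r^\beta+N^{-1/2})\qquad(r>0).$$
So $\mathbb Ee^{-|x^*w|^2/r^2}\le C_\rho r^\beta$ for fixed $r$ and large $N$. Markov's inequality then gives $\mathbb P(|Xw|\le r\sqrt n)\le(C_\rho r^\beta)^n$. The incompressible unit vectors of $\mathcal V$ have a $cr$-net of size $(C/r)^{\beta b}$. Since $n-b\ge\delta N/5$, a union bound succeeds for small $r$. ∎

**Lemma 2.** *Let $X$ be a layer with $n$ rows, and let $\mathcal V$ be deterministic of dimension $a\le b$. Let $\Pi$ be the orthogonal projection onto $X\mathcal V$. Let $y=\mathbf 1$, or $y=Xv$ for a deterministic unit vector $v\perp\mathcal V$. Put $S=|(1-\Pi)y|^2$. Then*
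$$\Pi_{ii}=a/n+O_\prec(N^{-1/2}),\qquad S=n-a+O_\prec(\sqrt N).$$
*If $y=Xv$, then also $\mathbb ES=n-a+O(1)$.*

*Proof.* Let $Q$ be an isometry with range $\mathcal V$, and let $x_i^*$ be row $i$ of $X$. Let $X^{(i)},y^{(i)},S^{(i)}$ be the objects with row $i$ deleted. Put
$$H_i=Q(Q^*X^{(i)*}X^{(i)}Q)^{-1}Q^*,\qquad w_i=H_iX^{(i)*}y^{(i)}\in\mathcal V .$$
These are independent of $x_i$. By Lemma 1, $\|H_i\|\le C/N$ and $|w_i|\le C$ w.o.p. With $e_i=y_i-x_i^*w_i$, the Sherman–Morrison formula gives
$$1-\Pi_{ii}=\frac1{1+x_i^*H_ix_i},\qquad ((1-\Pi)y)_i=(1-\Pi_{ii})e_i,\qquad S-S^{(i)}=(1-\Pi_{ii})|e_i|^2 .$$

We have $x_i^*H_ix_i=\operatorname{tr}H_i+O_\prec(N^{-1/2})$. Also $\operatorname{tr}(H_i-H_{i'})=O(1/N)$, because this matrix has rank at most two. So the $\Pi_{ii}$ agree with each other up to $O_\prec(N^{-1/2})$. They sum to $a$, which proves the first claim.

Since $S-S^{(i)}\prec1$, revealing the rows one at a time gives $S-\mathbb ES\prec\sqrt N$. For the mean, use the following identity, valid w.o.p.:
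$$S-(n-a)=\sum_i\Big(\bar y_i((1-\Pi)y)_i-(1-\Pi_{ii})\Big)=\sum_i\frac{\bar y_ie_i-1}{1+x_i^*H_ix_i}.$$
Average the $i$-th term over $x_i$. Its numerator has bounded moments and mean $O(1/N)$; when $y=Xv$ this uses $v\perp w_i$. Its denominator is at least $1$ and has fluctuations $O(N^{-1/2})$ in every $L^p$. The term therefore has mean $O(N^{-1/2})$.

If $y=Xv$, the numerator is, up to a constant, a quadratic form whose matrix has bounded trace norm. Its covariance with the denominator is thus $O(\|H_i\|)$. Expanding the denominator one order further shows that the term has mean $O(1/N)$. ∎

The next lemma follows a frame through the product, as in [19, 12, 9].

**Lemma 3.** *Let $Y$ be a product of $M\le N^D$ independent layers with $n_1,\dots,n_M$ rows. For $j\le b$,*
$$\xi_j(Y)=\sum_m\log(n_m-j)+O_\prec(1+M/N).$$
*Hence w.o.p. every unit interval contains at most $(\log N)^C(1+N/M)$ of the numbers $\xi_1(Y),\dots,\xi_b(Y)$.*

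*Proof.* Let $Z$ be an independent Gaussian matrix with $j$ columns. Then $U=Z(Z^*Z)^{-1/2}$ is a Haar isometry, with columns $u_1,\dots,u_j$. Put
$$r=\operatorname{dist}\big(Yu_j,\ \operatorname{span}(Yu_1,\dots,Yu_{j-1})\big)^2 .$$
Let $V$ consist of the top $j$ right singular vectors of $Y$. Choose a unit vector $w\in\operatorname{ran}U$ orthogonal to the first $j-1$ of them, depending only on $Y$ and $\operatorname{ran}U$. Then
$$s_j(Y)^2s_j(V^*U)^2\le s_j(YU)^2\le r\le\frac{|Yw|^2}{|u_j^*w|^2}\le\frac{s_j(Y)^2}{|u_j^*w|^2}.$$
Given $\operatorname{ran}U$, the vector $u_j$ is uniform on its unit sphere. Also $s_j(V^*U)\ge s_j(V^*Z)/\|Z\|$, and the square Gaussian matrix $V^*Z$ satisfies $\mathbb P(s_j(V^*Z)\le y)\le N^Cy$. So $|u_j^*w|$ and $s_j(V^*U)$ both exceed $e^{-\log^2N}$ w.o.p. Thus $\xi_j(Y)-\log r\prec1$.

Applying Gram–Schmidt after each layer gives $r=\prod_mr_m$. Conditionally on $U$ and the earlier layers, $r_m$ is a variable $S$ as in Lemma 2, with $a=j-1$. Hence $r_m=(n_m-j)(1+\zeta_m)$, where $\zeta_m\prec N^{-1/2}$ has conditional mean $O(1/N)$. The martingale bound gives
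$$\sum_m\log(1+\zeta_m)\prec\sqrt{M/N}+M/N .$$
The last assertion holds because consecutive values of $\sum_m\log(n_m-j)$ differ by at least $cM/N$. ∎

## 3. Singular vectors between two layers

Sections 3–5 use the following setting. The matrix $A$ is deterministic, with $b$ columns and rank $b$. Every unit interval contains at most $L$ of the $\xi_j(A)$, where $L\ge1$. Put
$$\varepsilon=\sqrt{L/N},\qquad\eta=\frac1{\sqrt{LN}}=\frac1{N\varepsilon},\qquad\text{and assume }\ \varepsilon\le(\log N)^{-C_1}.$$
The large constant $C_1$ is chosen last. No other logarithmic exponent depends on it.

Let $X$ and $X'$ be independent layers, with $X$ of size $n\times n'$, and let $T=XX'A$. By Lemma 1, w.o.p. $X'$ on $\operatorname{ran}A$ and $X$ on $\operatorname{ran}X'A$ multiply lengths by factors comparable to $\sqrt N$. In particular $s_\alpha(T)\asymp Ns_\alpha(A)$.

Write $T=\sum_{\alpha\le b}s_\alpha u_\alpha v_\alpha^*$, and define
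$$l_\alpha=X'Av_\alpha/s_\alpha\in\mathbb F^{n'},\qquad B_a=\sum_{\alpha\le a}l_\alpha l_\alpha^* .$$
Let $X^+$ be the inverse of $X:\operatorname{ran}X'A\to\operatorname{ran}T$, extended by zero on $(\operatorname{ran}T)^\perp$. Then $l_\alpha=X^+u_\alpha$, so w.o.p.
$$|l_\alpha|^2\asymp1/N,\qquad\|B_a\|\le C/N. \tag{1}$$
Let $\mathcal C(T)$ be the largest number of the $\xi_\alpha(T)$ in a closed interval of length $\eta$.

**Lemma 4.** *Let $u$ be a coordinate vector or $\mathbf 1/\sqrt{n'}$. For $0\le a\le b$,*
$$u^*B_au=\frac a{n'(n-a)}+O_\prec(\varepsilon/N).$$
*Taking differences in $a$ gives $|\mathbf 1^*l_\alpha|^2\prec\varepsilon$.*

*Proof.* Let $\mathcal V_a$ be the span of the top $a$ left singular vectors of $A$. Let $\Pi_a$ project onto $XX'\mathcal V_a$, and put $\widehat\Pi_a=\sum_{\alpha\le a}u_\alpha u_\alpha^*$.

For $\alpha\le a\le a'<b$, the formula $u_\alpha=XX'Av_\alpha/s_\alpha$ gives
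$$|(1-\Pi_{a'})u_\alpha|\le Cs_{a'+1}(A)/s_a(A).$$
For $1\le a'\le a<b$, a unit vector $y\in XX'\mathcal V_{a'}$ equals $Tv$ with $|v|\le C/(Ns_{a'}(A))$. Therefore
$$|(1-\widehat\Pi_a)y|\le Cs_{a+1}(A)/s_{a'}(A).$$
Let $a_\pm=a\pm\lceil L\log^2N\rceil$, truncated to $[0,b]$. By the hypothesis on $A$, we obtain $\Pi_{a_-}\le\widehat\Pi_a\le\Pi_{a_+}$ up to negligible errors in norm.

Now $B_a=X^+\widehat\Pi_aX^{+*}$, and $L/N^2\le\varepsilon/N$. It therefore suffices to prove the estimate, for every $a$, with $B_a$ replaced by
$$X^+\Pi_aX^{+*}=Q(Q^*X^*XQ)^{-1}Q^*,$$
where $Q$ is an isometry onto $X'\mathcal V_a$. With $v=QQ^*u/|Q^*u|$, the Schur complement formula gives
$$u^*Q(Q^*X^*XQ)^{-1}Q^*u=\frac{|Q^*u|^2}{\operatorname{dist}\big(Xv,\ X(\operatorname{ran}Q\cap v^\perp)\big)^2}.$$
(The left side is zero if $Q^*u=0$.) By Lemma 2 for $X'$, the numerator is $a/n'+O_\prec(N^{-1/2})$. By Lemma 2 for $X$, conditionally on $X'$, the denominator is $n-a+O_\prec(\sqrt N)$. Finally, $N^{-3/2}\le\varepsilon/N$. ∎

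We will use the elementary inequality
$$\Big|\frac{e^\xi}{e^\xi-e^{E+i\eta'}}-1_{\xi>E}\Big|\le\frac C{\eta'+|\xi-E|}\qquad(0\le\eta'\le1). \tag{2}$$

**Lemma 5.** *Fix $p$. On the event $\mathcal C(T)\le(\log N)^p$, we have $\max_\alpha\|l_\alpha\|_\infty\prec1/N$.*

*Proof.* Fix $j\le n'$. Let $x$ be column $j$ of $X$, and let $y^*$ be row $j$ of $X'$. Then $T=\widehat T+xy^*A$, where $\widehat T=\sum_{\gamma\le b}\hat s_\gamma\hat u_\gamma\hat v_\gamma^*$ is independent of $x$ and $y$.

By Lemma 1 for the two reduced layers, the matrix with columns $f_\gamma=A\hat v_\gamma/\hat s_\gamma$ has norm at most $C/N$ w.o.p. Put $p_\gamma=\hat u_\gamma^*x$ and $q_\gamma=Ny^*f_\gamma$. Independence gives
$$p_\gamma\prec1,\qquad q_\gamma\prec1,\qquad\max_a\Big|\sum_{\gamma\le a}p_\gamma q_\gamma\Big|\prec\sqrt N. \tag{3}$$
Interlacing gives $\mathcal C(\widehat T)\le\mathcal C(T)+2$. The rest of the argument is deterministic.

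Fix $\alpha$ and abbreviate $(s,u,v)=(s_\alpha,u_\alpha,v_\alpha)$. Put
$$\mathsf a=N(l_\alpha)_j=Ny^*Av/s,\qquad\mathsf b=x^*u,\qquad w_\gamma=\hat s_\gamma\hat v_\gamma^*v/s .$$
The equation $Tv=su$ reads $u=\sum_\gamma w_\gamma\hat u_\gamma+x\mathsf a/N$. Hence
$$\mathsf a=\sum_\gamma q_\gamma w_\gamma,\qquad\mathsf b=\sum_\gamma\bar p_\gamma w_\gamma+\frac{|x|^2}N\mathsf a,\qquad|w_\gamma|\le1+\frac{|p_\gamma\mathsf a|}N. \tag{4}$$
Pairing $T^*u=sv$ with $\hat v_\gamma$ gives
$$(s^2-\hat s_\gamma^2)w_\gamma=\hat s_\gamma^2\,(p_\gamma\mathsf a+\bar q_\gamma\mathsf b)/N. \tag{5}$$

There are $O_\prec(1)$ indices with $|\log\hat s_\gamma^2-\log s^2|\le\eta$. For these we use the bound on $w_\gamma$ in (4). For the other indices we use (5). Let $a$ be the number of $\gamma$ with $\log\hat s_\gamma^2>\log s^2+\eta$. By (2), the sum over these other indices of
$$\Big|\frac{\hat s_\gamma^2}{\hat s_\gamma^2-s^2}-1_{\gamma\le a}\Big|$$
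is $\prec1/\eta=N\varepsilon$. Substituting in (4) and using (3), we obtain
$$|\mathsf a+\mathsf q\,\mathsf b|+|\mathsf b-\mathsf p\,\mathsf a|\prec1+\varepsilon(|\mathsf a|+|\mathsf b|),$$
where
$$\mathsf q=\frac1N\sum_{\gamma\le a}|q_\gamma|^2,\qquad\mathsf p=\frac1N\Big(|x|^2-\sum_{\gamma\le a}|p_\gamma|^2\Big).$$
Both $\mathsf p$ and $\mathsf q$ are nonnegative and $\prec1$. The linear system on the left has determinant $1+\mathsf p\mathsf q\ge1$. Inverting it and absorbing the term with $\varepsilon$ gives $\mathsf a\prec1$. ∎

## 4. Replacing one row

Call a random vector in $\mathbb F^{n'}$ *admissible* if its coordinates are independent and centred, with bounded subgaussian norms. Say that a smooth function $\phi$ on $\mathbb F^{n'}$ has *size* $\vartheta\ge N^{-C}$ if the following holds for every admissible $w$ and $0\le r\le6$: each partial derivative of order $r$ in the real coordinates, evaluated at $w$, is tame and is $\prec\vartheta N^{-r/2}$. By the Leibniz rule, sizes multiply.

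**Lemma 6.** *If $\phi$ is even and has size $\vartheta$, and $x^*,y^*$ are rows of layers, then $|\mathbb E\phi(x)-\mathbb E\phi(y)|\prec\vartheta/N$.*

*Proof.* Let $\phi_3$ be a third partial derivative of $\phi$, so $\phi_3$ is odd. Let $w$ be admissible. The coordinates of $w$ and $-w$ have the same first two moments. Replace the coordinates of $w$ one at a time by those of an independent copy of $-w$, using Taylor's formula with a third-order integral remainder. Every vector that occurs is admissible. Thus
$$2|\mathbb E\phi_3(w)|=|\mathbb E\phi_3(w)-\mathbb E\phi_3(-w)|\prec N\cdot\vartheta N^{-3}. \tag{6}$$

Now replace the coordinates of $x$ by those of $y$, with a fourth-order remainder. In each step the first-order terms vanish. The second-order terms differ by $O_\prec(\vartheta N^{-2})$, because the variances differ by $O(1/N)$. The third-order terms are $O_\prec(\vartheta N^{-2})$ by (6). The remainders obey the same bound by the definition of size. There are $O(N)$ steps. ∎

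Let $\eta'=\eta(\log N)^{-p'}$ for a fixed $p'\ge0$. Define a smoothed counting function by
$$\mathcal N_E(Y)=\sum_j\varphi(\xi_j(Y)-E),\qquad\varphi(u)=\frac{\arg(1-e^{u-i\eta'})}{\pi-\eta'} .$$
The function $\varphi$ increases from $0$ to $1$, and
$$(\pi-\eta')\varphi'(u)=\frac{\sin\eta'}{2(\cosh u-\cos\eta')}\le\frac{C\eta'}{u^2+\eta'^2},\qquad\varphi'(u)\ge\frac c{\eta'}\ \text{ for }|u|\le\eta'. \tag{7}$$

In the next lemma $X$ has $n-1$ rows. Call a realization of $T=XX'A$ *regular* if $\mathcal C(T)\le(\log N)^p$ for a fixed $p$, and the bounds of (1) and Lemmas 4 and 5 hold. Let $T_x$ be $T$ with the row $x^*X'A$ appended. Put
$$\mathcal Z_E(x)=\mathcal N_E(T_x)-\mathcal N_E(T),\qquad a(E)=\#\{\alpha:\xi_\alpha(T)>E\}.$$
By interlacing, $0\le\mathcal Z_E\le1$.

**Lemma 7.** *Fix a regular $T$. Let $\mathcal E$ be a set of at most $N^C$ real numbers, and let $\Psi:\mathbb R^{\mathcal E}\to\mathbb R$ satisfy $[\Psi]\le1$. For rows $x^*,y^*$ of layers, put*
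$$\Delta=\mathbb E\Psi\big((\mathcal Z_E(x))_{E\in\mathcal E}\big)-\mathbb E\Psi\big((\mathcal Z_E(y))_{E\in\mathcal E}\big).$$

*(a) We have $\sup_{E\in\mathbb R}\mathcal Z_E(x)\prec\varepsilon$ and $\Delta\prec\varepsilon/N$.*

*(b) Suppose $x$ has i.i.d. coordinates with variance $1$ and fourth cumulant $\kappa$. Let $k\le b$ and $y=e^{-\kappa k/(2nn')}g$, with $g$ standard Gaussian. If $a(E)=k+O_\prec(L)$ for all $E\in\mathcal E$, then $\Delta\prec\varepsilon^2/N$.*

*Proof.* **(a)** Put $c_\alpha=s_\alpha^2/(s_\alpha^2-e^{E+i\eta'})$ and $B=B_{a(E)}$. The matrix determinant lemma gives
$$(\pi-\eta')\mathcal Z_E=\arg\Big(1+\sum_\alpha c_\alpha|x^*l_\alpha|^2\Big)=\arg(1+\theta_E),$$
where
$$\theta_E(x)=\sum_\alpha\big(c_\alpha-1_{\alpha\le a(E)}\big)\frac{|x^*l_\alpha|^2}{1+x^*Bx}.$$
Each $c_\alpha$ has argument in $[0,\pi-\eta']$, so $|1+\sum c_\alpha|x^*l_\alpha|^2|\ge\sin\eta'$. This makes all the derivatives below tame. By (2) and the bound on $\mathcal C(T)$,
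$$\sum_\alpha|c_\alpha-1_{\alpha\le a(E)}|\prec1/\eta=N\varepsilon. \tag{8}$$
Since $\max_\alpha|x^*l_\alpha|^2\prec1/N$, the first claim follows.

By (1) and Lemma 5, the function $x^*l_\alpha$ has size $N^{-1/2}$. The first and second partial derivatives of $x^*Bx$ are $\prec1/N$, so $(1+x^*Bx)^{-1}$ has size $1$. By (8), $\theta_E$ has size $\varepsilon$. The chain rule now shows that $\Psi(\mathcal Z)-\Psi(0)$ has size $\varepsilon$. This function is even, so Lemma 6 proves (a).

**(b)** By the chain rule and Taylor's formula, the even function
$$\Psi(\mathcal Z)-\Psi(0)-\frac1{\pi-\eta'}\sum_E\partial_E\Psi(0)\operatorname{Im}\theta_E$$
has size $\varepsilon^2$. By Lemma 6 it contributes $O_\prec(\varepsilon^2/N)$ to $\Delta$. In view of (1) and (8), it remains to prove that
$$\mathbb E\frac{|x^*l|^2}{1+x^*Bx}-\mathbb E\frac{|y^*l|^2}{1+y^*By}\prec\frac\varepsilon N\qquad\text{for }l=\frac{l_\alpha}{|l_\alpha|}. \tag{9}$$

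Put $b_0=k/(n'(n-k))$, $t=1+\operatorname{tr}B$ and $\omega=x^*Bx-\operatorname{tr}B$. Lemma 4 gives
$$B_{jj}=b_0+O_\prec(\varepsilon/N),\qquad t=\frac n{n-k}+O_\prec(\varepsilon),\qquad|\mathbf 1^*l|^2\prec N\varepsilon. \tag{10}$$
We have $\|\omega\|_{L^r}=O(N^{-1/2})$ for every fixed $r$, and $t+\omega\ge1$. Therefore
$$\mathbb E\frac{|x^*l|^2}{t+\omega}=\frac1t-\frac{\mathbb E|x^*l|^2\omega}{t^2}+\frac{\mathbb E\omega^2+\Gamma}{t^3}+O(N^{-3/2}),\qquad\Gamma=\mathbb E(|x^*l|^2-1)\omega^2 .$$
Write $l(j)$ for the coordinates of $l$. The covariance formula for quadratic forms gives
$$\mathbb E|x^*l|^2\omega=\frac2\beta\,l^*Bl+\kappa\sum_j|l(j)|^2B_{jj},\qquad\mathbb E\omega^2=\frac2\beta\operatorname{tr}B^2+\kappa\sum_jB_{jj}^2 .$$

We claim that $\Gamma\prec\varepsilon/N$. It is the joint cumulant of the three quadratic forms with matrices $J=ll^*$, $B$ and $B$. Expand it over the partitions of the six coordinate factors that connect the three forms. Singleton blocks contribute zero. Every other block forces its indices to be equal and contributes a bounded constant.

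A partition with three blocks gives the trace of a product of $J,B,B$ or their transposes, which is $O(N^{-2})$. The partition with one block gives $\sum_jJ_{jj}B_{jj}^2=O(N^{-2})$.

With two blocks there are two summation indices. Call a matrix a *link* if it carries both of them. At least one matrix is a link, and there are three cases.

* If $J$ is not a link, then some $B$ is. The sum is at most $\sum_j|J_{jj}|\cdot\sqrt{n'}\,\|B\|^2=O(N^{-3/2})$.
* If $J$ and some $B$ are links, the sum is at most $\|J\|_{\rm HS}\|B\|_{\rm HS}\|B\|=O(N^{-3/2})$.
* If only $J$ is a link, the sum is $|\sum_jB_{jj}l(j)|^2$. By (10) this is $\prec b_0^2N\varepsilon+\varepsilon^2/N\prec\varepsilon/N$.

This proves the claim. Comparing with the same expansion for $g$, and using (10), we get
$$\mathbb E\frac{|x^*l|^2}{1+x^*Bx}-\mathbb E\frac{|g^*l|^2}{1+g^*Bg}=-\frac{\kappa b_0}{t^2}+\frac{\kappa b_0(t-1)}{t^3}+O_\prec\Big(\frac\varepsilon N\Big)=-\frac{\kappa k}{nn'}\cdot\frac1{t^2}+O_\prec\Big(\frac\varepsilon N\Big).$$
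On the other hand, for $\nu=1+O(1/N)$,
$$\frac d{d\nu}\,\mathbb E\frac{\nu|g^*l|^2}{1+\nu g^*Bg}=\mathbb E\frac{|g^*l|^2}{(1+\nu g^*Bg)^2}=\frac1{t^2}+O(N^{-1/2}).$$
Integrating from $\nu=1$ to $\nu=e^{-\kappa k/(nn')}$ proves (9). ∎

## 5. No overcrowding

Lemmas 5 and 7 assume a bound on $\mathcal C(T)$. We now prove it. The Gaussian step adapts an argument of Erdős, Schlein and Yau [5]. The second step is a self-consistent comparison, in the spirit of [13].

**Lemma 8.** *In the setting of Section 3, $\mathcal C(T)\prec1$.*

*Proof.* Take $\eta'=\eta$ throughout.

**Step 1: $X$ is standard Gaussian.** Condition on $X'$. Then $TT^*$ has the law of $W=\sum_{\alpha\le b}d_\alpha g_\alpha g_\alpha^*$, where $d_\alpha=s_\alpha(X'A)^2$ and the $g_\alpha$ are independent standard Gaussian vectors. By Lemma 1, w.o.p. a unit interval contains at most $CL$ of the $\log d_\alpha$.

Suppose $\mathcal C=\mathcal C(T)\ge\log^3N$, and choose $E$ so that $[E,E+\eta]$ attains this count. Put $z=e^{E+i\eta}$, $W_\alpha=W-d_\alpha g_\alpha g_\alpha^*$ and $w_\alpha=g_\alpha^*(W_\alpha-z)^{-1}g_\alpha$. By (7) and the Sherman–Morrison formula,
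$$\frac{c\,\mathcal C}\eta\le\operatorname{Im}\operatorname{tr}W(W-z)^{-1}=\sum_\alpha\frac{d_\alpha\operatorname{Im}w_\alpha}{|1+d_\alpha w_\alpha|^2}. \tag{11}$$

Expand $g_\alpha$ in an ordered eigenbasis of the independent matrix $W_\alpha$. W.o.p. all coordinates are $\prec1$, and the squared moduli of any $r\ge\log^2N$ consecutive coordinates sum to at least $r/2$. These events do not depend on $E$. Interlacing and (2) then give
$$c\,\mathcal C/\eta\le|z|\operatorname{Im}w_\alpha\le|zw_\alpha|\prec N+\mathcal C/\eta .$$

Each term in (11) is at most $|w_\alpha|/\operatorname{Im}w_\alpha\prec1+N\eta/\mathcal C$. Moreover, it is $O(1/N)$ unless $N^{-1}\le d_\alpha|w_\alpha|\le N$. That condition forces $|\log d_\alpha-E|\le C\log N$, which holds for $O_\prec(L)$ indices. Hence
$$\mathcal C\prec L\eta+LN\eta^2/\mathcal C\le2 .$$

**Step 2: $X$ is general.** Let $\mathcal E$ consist of the points of $\eta\mathbb Z$ within a large constant distance of some $\xi_\alpha(A)+2\log N$. This is a deterministic set of polynomial size. Define
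$$\mathcal S(Y)=\log\sum_{E\in\mathcal E}\exp\big(\mathcal N_E(Y)-\mathcal N_{E+\eta}(Y)\big).$$
By (7) and Lemma 1, for any choice of the two layers, w.o.p.
$$c\,\mathcal C(T)\le\mathcal S(T)\le C(\mathcal C(T)+\log N). \tag{12}$$
Appending a row changes $\mathcal S$ by at most $1$. As a function of the variables $\mathcal N_E$, it satisfies $[\mathcal S]\le C$, because the derivatives of log-sum-exp are the cumulants of a random coordinate vector.

Let $T_i$ be $T$ with the first $i$ rows of $X$ replaced by standard Gaussian rows. Let $T_i^\circ$ be $T_i$ with row $i$ deleted, and put
$$f(R)=\max_{0\le i\le n}\mathbb P(\mathcal S(T_i)>R).$$
By Step 1, $\mathbb P(\mathcal S(T_n)>R_0)$ is negligible for some $R_0=(\log N)^C$. Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$.

Let $R_0\le R\le R_0+4\log^2N$. Conditionally on everything except row $i$, compare the expectations of $\chi(\mathcal S(T_{i-1})-R)$ and $\chi(\mathcal S(T_i)-R)$. They are equal unless
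$$R-1<\mathcal S(T_i^\circ)<R+2 .$$
This event has probability at most $f(R-2)$. On it, $T_i^\circ$ is regular outside an event of negligible probability, by (12) and Lemmas 4 and 5. Lemma 7(a) then bounds the difference by $(\log N)^C\varepsilon/N$.

Sum over the rows and take $C_1$ large. This gives
$$f(R+1)\le\tfrac12f(R-2)+\text{negligible}.$$
Iterating $\lceil\log^2N\rceil$ times shows that $f(R_0+4\log^2N)$ is negligible. Now use (12). ∎

## 6. Proof of Theorem A

Choose $L=(\log N)^{q'}(1+N/M)$, with $q'\ge q$ large enough for the last assertion of Lemma 3 to hold for products of $M-2$ layers. Define $\varepsilon$ and $\eta$ as in Section 3. The lower bound on $M$ ensures that $\varepsilon\le(\log N)^{-C_1}$ and $I\subset[1,(1-\delta/2)N]$. Moreover,
$$\varepsilon\prec M^{-1/2}+N^{-1/2},\qquad\eta=\varepsilon/L\le\varepsilon M/N .$$
It suffices to bound the difference in the theorem by $O_\prec(\varepsilon M/(Nh))$. We may assume $h\ge\eta$, since otherwise this is trivial.

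**Regularization.** We smooth the individual singular values through the counting function, following an idea of Landon, Lopatto and Marcinek [15]. By Lemma 8, there is $p$ such that $\mathcal C(T)\le(\log N)^p$ w.o.p. Take $\eta'=\eta(\log N)^{-p-2}$. For $Y$ of rank at least $b$, define
$$\tilde\xi_j(Y)=\eta\sum_{E\in\eta\mathbb Z}\Big(\chi\big(\mathcal N_E(Y)-j+1\big)-1_{E\le0}\Big),\qquad\Phi(Y)=F\Big(\Big(\frac{\tilde\xi_j(Y)+\sigma_k}h\Big)_{j\in I}\Big).$$
The sum has finitely many nonzero terms. Set $\Phi(Y)=0$ if the rank is less than $b$. Then $\Phi$ depends only on the nonzero singular values.

If $\mathcal C(T)\le(\log N)^p$, summing the tails in (7) gives
$$\mathcal N_E(T)\ge j-o(1)\ \text{ for }E\le\xi_j(T)-\eta,\qquad\mathcal N_E(T)\le j-1+o(1)\ \text{ for }E\ge\xi_j(T)+\eta. \tag{13}$$
Hence $|\tilde\xi_j(T)-\xi_j(T)|\le3\eta$.

**Reduction to two layers.** Write any product of $M$ independent layers as $XX'A_0$, and condition on $A_0$. Let $A$ have as columns the top $b$ left singular vectors of $A_0$, each multiplied by its singular value. By Lemma 3, $A$ satisfies the hypothesis of Section 3 w.o.p.

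The singular values of $XX'A_0$ and of $T=XX'A$, padded with zeros, differ by at most $CNs_b(A)$ w.o.p. For $j\in I$,
$$Ns_b(A)\le Ce^{-cN/L}s_j(T),$$
and $e^{-cN/L}$ is negligible. The function $s\mapsto\varphi(2\log s-E)$ has Lipschitz constant at most $Ce^{-E/2}/\eta'$. So the two matrices have the same $\mathcal N_E$, up to a negligible error, for $E\ge\xi_j(T)-1$.

By (13) and the monotonicity of $\mathcal N_E$ in $E$, they also have the same $\xi_j$ and $\tilde\xi_j$ for $j\in I$, up to negligible errors. We may therefore replace $XX'A_0$ by $T$ inside $\Phi$. It also follows that replacing $\xi_j$ by $\tilde\xi_j$ in the theorem costs $O(\eta/h)$, which is acceptable.

**Telescoping.** Let $G_m$ be independent Gaussian $N_m\times N_{m-1}$ matrices with entry variance $\exp(-\kappa_mk/(N_mN_{m-1}))$. These are layers. Put
$$P_m=G_M\cdots G_{m+1}X_m\cdots X_1 .$$
Then $P_M=P$, and $(\xi_j(P_0)+\sigma_k)_j$ has the law of $(\xi_j(P^{\rm G}))_j$. It remains to show that, for each $m$,
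$$|\mathbb E\Phi(P_m)-\mathbb E\Phi(P_{m-1})|\prec\frac\varepsilon{Nh}. \tag{14}$$

Let $Y$ be a fixed $N_m\times N_0$ matrix. By Gaussian invariance, the law of the nonzero singular values of $G_M\cdots G_{m+1}Y$ depends only on the nonzero singular values of $Y$. It does not change if we replace $Y$ by $Y^*$ and give $G_{m+1}$ exactly $N_0$ columns. Taking adjoints, this is the law of the nonzero singular values of $Y\mathcal G$, where $\mathcal G$ is a product of $M-m$ independent Gaussian layers.

So (14) compares $X_mY'$ with $G_mY'$, where $Y'=X_{m-1}\cdots X_1\mathcal G$ is a product of $M-1$ independent layers. By the reduction above, it suffices to compare $X_mX'A$ with $G_mX'A$.

**One row.** Replace the rows of $X_m$ by those of $G_m$ one at a time. In a given step, let $T$ be the product with the current row deleted, and condition on everything except that row. By Lemmas 4, 5 and 8, $T$ is regular w.o.p.

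By Lemma 7(a), $\sup_E\mathcal Z_E=o(1)$ w.o.p. for either choice of the row. So by (13), appending the row changes only those terms of $\tilde\xi_j$ with $|E-\xi_j(T)|<\eta$. There are at most two such grid points for each $j\in I$. Let $\mathcal E$ be the set of all of them. Then $a(E)=k+O_\prec(L)$ for $E\in\mathcal E$.

Thus w.o.p. $\Phi(T_x)=\Psi((\mathcal Z_E(x))_{E\in\mathcal E})$, where $\Psi$ is obtained by freezing all the other terms. Since $h\ge\eta$ and $[F]\le1$, the chain rule gives $[\Psi]\le C\eta/h$. By Lemma 7(b), replacing the row changes the expectation by
$$O_\prec\Big(\frac\eta h\cdot\frac{\varepsilon^2}N\Big)=O_\prec\Big(\frac\varepsilon{N^2h}\Big).$$
Summing over the $N_m\le KN$ rows proves (14), and hence Theorem A. ∎

## 7. Consequences

### Proof of Corollary B

**(a)** We have $\sigma_k=O(M/N)$. So by Lemma 3, after enlarging the exponent in the definition of $I$, w.o.p. only indices in $I$ give points in a fixed compact set. This holds for both processes.

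Let $f$ be a finite positive combination of translates and dilates of the bump $e^{-1/(1-y^2)}1_{|y|<1}$. Direct differentiation gives
$$|f^{(r)}|\le C_f(\log N)^{12}(f+N^{-1})\qquad(r\le6).$$
Hence $F(y)=\exp(-\sum_{j\in I}f(y_j))$ satisfies $[F]\le C_f(\log N)^{72}$. Apply Theorem A to $F$ divided by this bound. The Laplace functionals of the two processes at $f$ then differ by $o(1)$.

Such functions $f$ form a cone, so $\sum_jf(y_j)$ has the same limit law for both processes. In particular, the counts in compact sets are tight. Every nonnegative continuous function of compact support is a uniform limit of such $f$ with uniformly bounded supports. This proves (a).

**(b)** For $P^{\rm G}$, the three statements are Theorems 1.3, 1.2 and 1.1 of [17], and the limiting distribution functions are continuous. Apply Theorem A with $k=1$, with $F$ a smoothed indicator of a half-line, and with
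$$h=(M/N)^{2/3},\qquad h=1,\qquad h=(M/N)^{1/2}$$
respectively. In each case the error tends to zero, and $\sigma_1=O(M/N^2)=o(h)$. ∎

### Proof of Theorem C

**Integrability.** We have $s_N(X_1)\ge N^{-1/2}\min_i\mathrm{dist}_i$, where $\mathrm{dist}_i$ is the distance of row $i$ from the span of the other rows. A unit normal to that span has a coordinate of modulus at least $N^{-1/2}$. The density bound therefore gives $\mathbb P(\mathrm{dist}_i\le y)\le C\sqrt N\,y$. Since
$$\prod_ms_N(X_m)\le s_k(P)\le\prod_m\|X_m\|,$$
we obtain $\mathbb E\xi_k(P)^2\le M^2N^C$.

**Approximate additivity.** Put $a_M=\mathbb E\sum_{j\le k}\xi_j(X_M\cdots X_1)$. This sequence is subadditive. By Kingman's theorem,
$$a:=2\sum_{j\le k}\Lambda_j=\lim_M\frac{a_M}M=\inf_M\frac{a_M}M .$$

For fixed $Y$ and $Y'$, let $V$ consist of the top $k$ right singular vectors of $Y$, and $U$ of the top $k$ left singular vectors of $Y'$. Then
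$$\prod_{j\le k}s_j(YXY')\ge|\det(V^*XU)|\prod_{j\le k}s_j(Y)s_j(Y').$$
By the Cauchy–Binet formula, $\det(V^*XU)$ is affine in each entry of $X$, and it has a coefficient of modulus at least $\binom Nk^{-1}$.

For one entry $x$ and any $u,v\in\mathbb F$, the density and moment bounds give
$$\mathbb E\log|ux+v|\ge\log\max(|u|,|v|)-C .$$
Applying this to the $N^2$ entries in turn yields $\mathbb E\log|\det(V^*XU)|\ge-CN^2$. Hence
$$a_{M+M'+1}\ge a_M+a_{M'}-CN^2 .$$
Iterating gives $(M+1)a\ge a_M-CN^2$. Since $a\le a_1\le CN^2$, we conclude that $Ma\le a_M\le Ma+CN^2$. Subtracting the corresponding bound for $k-1$ gives
$$|\mathbb E\xi_k(P)-2M\Lambda_k|\le CN^2. \tag{15}$$
The same estimate holds for Gaussian factors.

**Comparison.** Take $M=N^4$ and $h=N^6$ in Theorem A. Let $F$ depend only on $y_k$ and equal $cy_k$ on $[-1,1]$. By Lemma 3, $|\xi_k|\le N^5$ w.o.p. for both products. By the integrability bound, the complementary event contributes negligibly. Thus
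$$|\mathbb E\xi_k(P)+\sigma_k-\mathbb E\xi_k(P^{\rm G})|\le(\log N)^CMN^{-3/2}.$$
Divide by $M$, and use (15) and $\sigma_k=\kappa kM/N^2$. The Gaussian exponents are given by
$$2\Lambda_k^{\rm G}=\log(2/\beta)+\psi\big(\beta(N-k+1)/2\big),$$
by Newman [19] for $\beta=1$ and Forrester [6] for $\beta=2$. This proves the formula. The statement about spacings follows by applying it with $\delta/2$ and using $\psi'(y)\sim1/y$. ∎
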